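\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\ve{\varepsilon}
\def\R{\mathbb{R}}
\def\s{\sigma}
\def\cP{\mathcal P}
\def\cH{\mathcal H}
\def\cG{\mathcal G}
\def\cU{\mathcal U}
\def\cV{\mathcal V}
\def\cR{\mathcal R}
\def\sT{\mathsf T}
\def\sA{\mathsf A}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title[White noise selects the blow-up profile]
{Additive white noise selects a single blow-up point and a universal profile in reaction diffusion equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Solutions of $u_t=u_{xx}+f(u)+\s\dot W$, with space--time white noise and $f(u)=(u_+)^p$ or $e^u$, are known to explode. We prove that for every initial datum, almost surely, they do so at exactly one point, at the rate of the ODE and with the stable logarithmic profile. The result extends to a general class of convex reactions, to every dimension for colored noise, and to the renormalized quadratic equation with white noise in dimensions two and three.
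\end{abstract}

\maketitle

\section{Introduction}

This paper describes the singularity formed by the solutions of
\begin{equation}\label{SPDE}
u_t=\Delta u+f(u)+\s\dot W(x,t).
\end{equation}
In the basic case $x\in(0,1)$, $u$ vanishes at the endpoints, $\dot W$ is space--time white noise and $\s>0$. The reaction $f$ is nonnegative and convex, and
$$
F(r):=\int_r^\infty\frac{d\xi}{f(\xi)}<\infty\qquad\text{for large }r.
$$

Fern\'andez Bonder and Groisman \cite{FG} proved that the maximal existence time $T$ is finite almost surely. The integral condition is also necessary \cite{FN}. Criteria for explosion have since been found for multiplicative noise and on the line \cite{DKZ,FKN,JO,SZ}. The asymptotically exponential law of $T$ for small noise, predicted in \cite{FG}, was obtained in \cite{GSS} for $|u|^{p-1}u$ with $1<p<5$. These works decide whether and when the solution explodes. As far as we know, the rate, the blow-up set and the profile have not been determined for any equation of the form \eqref{SPDE} on a bounded domain.

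For $\s=0$ these questions have many different answers, see \cite{QS}. Already for $f(u)=u^p$ in one dimension, there may be any finite number of blow-up points \cite{M} and there are infinitely many profiles \cite{BK,HV93}. In high dimensions the rate may differ from that of the ODE. One profile is stable \cite{MZ97}, and Herrero and Vel\'azquez \cite{HV92} proved that in one dimension it is topologically generic with respect to the initial datum. This is the closest precedent of our result. According to \cite{DGZ}, their extension to higher dimensions was never published. For reactions without scale invariance, the corresponding profile was found for radially decreasing solutions by Chabi and Souplet \cite{CS} and Chabi \cite{C}. The first order behavior of nonradial solutions is studied in \cite{FII}, assuming the ODE rate.

We show that when $\s>0$ only one of these behaviors survives. Suppose that $\log f$ is concave near infinity and that $f'^2/(ff'')\to q\in[1,\infty)$. This covers $(u_+)^p$ for every $p>1$, with $q=p/(p-1)$, and $e^u$, with $q=1$. Then, \emph{for every initial datum and with probability one, the solution blows up at a single interior point $X$, and}
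\begin{equation}\label{main}
F(u(x,t))\sim T-t+\frac{|x-X|^2}{8q\,\big|\log|x-X|\big|}
\qquad\text{as }(x,t)\to(X,T).
\end{equation}
This is Theorem \ref{teo.profile}. For the power it reads
$$
u(x,t)\sim\Big[(p-1)(T-t)+\frac{(p-1)^2}{8p}\,\frac{|x-X|^2}{|\log|x-X||}\Big]^{-1/(p-1)}.
$$
The ODE rate does not need the limit $q$ (Theorem \ref{teo.rate}). For single-point blow-up this limit can be replaced by the bound $f(r)\ge r(\log r)^\gamma$ with $\gamma>2$, and the exponent $2$ is sharp (Theorem \ref{teo.point} and Remark \ref{sharp}).

The same results hold in smooth bounded domains of any dimension for spatially colored noise, with no restriction on $p$. They also hold with white noise in dimensions two and three for $f(u)=u^2$. There the solution is a distribution and the equation has to be renormalized.

The noise is negligible at the scale of the singularity, so the selection does not come from the local dynamics. It comes from the dependence of the explosion time $T(h)$ on an added deterministic force $h$. This function is monotone and its superlevel sets are convex. By the Cameron--Martin theorem, properties that hold for almost every $h$ in a plane hold almost surely at $h=0$. Thus $T(h)$ has a first derivative along positive forces, and its level curves have a second derivative. The first fact gives the rate. The second excludes two blow-up points, which would produce a corner in a level curve, and degenerate profiles, which would produce infinite curvature.

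Monotone families of solutions have been used to remove unstable singularities in the obstacle problem \cite{FRS} and in mean curvature flow \cite{CCMS}, where the perturbation of degenerate cylindrical singularities is studied in \cite{SX}. Our local analysis adapts the methods of \cite{GK85,GK89,FK,HV93,V}, as indicated below.

\subsection*{Organization of the paper}
Section \ref{formulation} states the hypotheses and reduces the equations to one PDE with random coefficients. Section \ref{time} studies $T(h)$ and obtains the rate. Section \ref{set} identifies the blow-up set. Section \ref{similar} classifies the possible behaviors near the blow-up point, and Section \ref{profile} discards the degenerate ones and proves \eqref{main}.

\section{Formulation of the problem}\label{formulation}

We always assume
\begin{itemize}
\item[(H0)] $f:\R\to[0,\infty)$ is convex. On some half-line $[r_0,\infty)$, $r_0>0$, it is $C^2$, $f$ and $f'$ are positive, $\log f$ is concave and $F$ is finite.
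\end{itemize}
At times we add one of the conditions
\begin{itemize}
\item[(H1)] $f(r)\ge r(\log r)^\gamma$ for some $\gamma>2$ and all large $r$;
\item[(H2)] $f'(r)^2/(f(r)f''(r))\to q\in[1,\infty)$ as $r\to\infty$.
\end{itemize}
Under (H2), $f'F\to q$ by l'H\^opital's rule. Also $(f/f')'\to1-1/q<1$, so $f$ grows faster than a superlinear power and (H1) holds. Below $r_0$, $f'$ is the right derivative.

Let $\omega=F^{-1}$, so that $\omega'=-f(\omega)$. The concavity of $\log f$ gives, on $[r_0,\infty)$ and for each $M>0$,
\begin{equation}\label{logc}
f'\le Cf,\qquad f'F\ge1,\qquad \omega(\eta)+M\le\omega(e^{-CM}\eta).
\end{equation}

\subsection*{Problem (A)}
Here $D\subset\R^d$ is a smooth bounded domain, $u=0$ on $\partial D$ and $u_0\in C_0(\overline D)$. If $d=1$, the noise is space--time white. If $d\ge2$, it is white in time with spatial covariance $|x-y|^{-\varsigma}$, $0<\varsigma<2$. The solution $Z$ of $Z_t=\Delta Z+\s\dot W$ with zero data is H\"older continuous in $(x,t)$. The solution of \eqref{SPDE} is $u=v+Z$, where $v_t=\Delta v+f(v+Z)$.

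We have $T<\infty$ a.s.\ by \cite[Section 3]{FG}. That argument does not use the sign of $u_0$. Of the noise it only requires that its integral against the first eigenfunction be a nonzero multiple of a Brownian motion.

\subsection*{Problem (B)}
Here $D=\mathbb T^d$, $d=2,3$, the noise is space--time white, $f(r)=r^2$ and $u_0$ is continuous. We renormalize as in \cite{DD}. Let $\Xi$ be the stationary solution of $\Xi_t=\Delta\Xi-\Xi+\s\dot W$ and $\Xi^{:2:}$ its Wick square. They are continuous in time with values in the H\"older--Besov spaces $\mathcal C^{-1/2-\ve}$ and $\mathcal C^{-1-\ve}$ for every $\ve>0$ \cite{DD,MWX}. The solution is by definition $\Xi+\psi$, where
\begin{equation}\label{wick}
\psi_t=\Delta\psi+\psi^2+2\Xi\psi+\Xi^{:2:}+\Xi,\qquad \psi(0)=u_0-\Xi(0).
\end{equation}
Multiplication is continuous on $\mathcal C^r\times\mathcal C^{r'}$ if $r+r'>0$. The usual fixed point argument therefore gives a unique maximal solution, with $\psi\in C((0,T);\mathcal C^{3/5})$. Only $\psi$ explodes.

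It is enough to work on the event $\{T>t_{\rm in}\}$ for each rational $t_{\rm in}>0$, and we take $t_{\rm in}$ as the new origin of time. We remove the distributions from \eqref{wick} by a transformation like that of \cite{HL}. Solve the linear problems
$$
a_t=\Delta a+2\Xi a,\quad a(0)=1,\qquad
Y_t=\Delta Y+2\Xi Y+\Xi^{:2:}+\Xi,\quad Y(0)=0.
$$
By the Schauder estimates, $a$ and $Y$ have any spatial regularity below $3/2$ and $1$ respectively, and $a,\nabla a,Y$ are H\"older continuous in $(x,t)$. Moreover $a>0$. Indeed, if $J_t=\Delta J+2\Xi$ and $J(0)=0$, then $\tilde a=e^{-J}a$ solves $\tilde a_t=\Delta\tilde a+2\nabla J\cdot\nabla\tilde a+|\nabla J|^2\tilde a$, so $\tilde a\ge1$. Put $\psi=Y+av$, $b=2\nabla a/a$ and $Z=Y/a$. Then $\psi=a(v+Z)$, and \eqref{wick} becomes
$$
v_t=\Delta v+b\cdot\nabla v+a(v+Z)^2.
$$
These identities are justified by mollifying $\Xi$ and $\Xi^{:2:}$.

Adding a smooth force $h$, compactly supported in positive times, to $\s\dot W$ changes $(\Xi,\Xi^{:2:})$ into $(\Xi+H,\Xi^{:2:}+2\Xi H+H^2)$, where $H_t=\Delta H-H+h$. The new $\psi$, plus $H$, solves \eqref{wick} with $h$ added on the right. This adds $h/a$ to the equation for $v$.

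Again $T<\infty$ a.s. Let $E_n$ be the event that every solution of \eqref{wick} started at time $n$ explodes by time $n+1$. By comparison, it suffices to test constant integer data. Restart the transformation at time $n$ and add a force equal to a constant $K$ on $[n,n+1]$. Then $m=\min v$ satisfies $m'\ge cm^2-C+cK$, which for large $K$ has no solution on a unit interval. Hence $E_n$ has positive probability after some deterministic shift of the noise, and by the Cameron--Martin theorem also without it. Since time shifts of the noise are ergodic, some $E_n$ occurs a.s.

\subsection*{The pathwise problem}
In both cases, adding $h\in C_c^\infty(D\times(0,\infty))$ to $\s\dot W$ replaces its law by an equivalent one, and leads to
\begin{equation}\label{path}
\cP v:=v_t-\Delta v-b\cdot\nabla v=af(v+Z)+h/a,\qquad v=0\ \text{ on }\partial D.
\end{equation}
The random functions $a>0$, $b$ and $Z$ are H\"older continuous on bounded time intervals and do not depend on $h$. In (A), $a=1$ and $b=0$.

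We denote by $v^h$ the solution of \eqref{path}, which is classical for $t>0$, and by $T(h)$ its maximal time. We put $u^h=v^h+Z$, and we omit $h$ when $h=0$. Thus \emph{in Problem} (B) \emph{the letter $u$ now stands for $\psi/a$}. We write $\tau=T-t$. The constants $c,C>0$ may depend on the realization of the noise.

Since $f\ge0$, $v^h$ is bounded below on bounded time intervals. By comparison and continuous dependence, $T(h)$ is nonincreasing and lower semicontinuous. A convex combination of solutions is a supersolution, so the sets $\{h:T(h)>t\}$ are convex.

Let $U_h$ be the solution, with zero data, of the linearized equation
$$
\cP U_h=VU_h+h/a,\qquad V=af'(u),
$$
and let $\cG(t,t')$ be the propagator of $\cP-V$. For $t<T\wedge T(h)$,
\begin{equation}\label{convex}
u^h=u+U_h+\cR,\qquad (\cP-V)\cR=a\big[f(u^h)-f(u)-f'(u)(u^h-u)\big].
\end{equation}
The remainder $\cR$ has zero data, so $\cR\ge0$.

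Fix a countable family $\cH$ of forces $\varphi(x)\zeta(t)$. Here $\varphi$ ranges over a countable subset of $C_c^\infty(D)$ that is dense in $C_0(\overline D)$ and contains a nonzero nonnegative function. The factor $\zeta$ ranges over smooth probability densities, one supported in each rational subinterval of $(0,\infty)$. If $\zeta$ concentrates just before $t_1\in(0,T)$, then $U_{\varphi\zeta}(t_1)\to\varphi/a(\cdot,t_1)$ uniformly. Hence
\begin{equation}\label{dense}
\{U_k(t_1):k\in\cH,\ \operatorname{supp}k\subset\{t<t_1\}\}\quad\text{is dense in }C_0(\overline D).
\end{equation}

Finally, let $d_D$ be the distance to $\partial D$, with $d_D=1$ on the torus. On bounded time intervals, the Gaussian estimates for the Green function $G$ of $\cP$ and its gradient \cite[Chapter IV, \S16]{LSU} give
\begin{equation}\label{green}
|\nabla_xG(x,t;y,t')|+\frac{G(x,t;y,t')}{d_D(x)}\le\frac{C}{(t-t')^{(d+1)/2}}\,e^{-c|x-y|^2/(t-t')}.
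\end{equation}

\section{The explosion time and the blow-up rate}\label{time}

Call a force $h_0$ \emph{admissible} if it is nonnegative, not zero, and supported in $\{t<T\}$. We first show that lowering such a force delays the explosion at least linearly. The proof is a concave truncation in the manner of \cite{BCMR}, modified to tolerate the rough term $Z$.

\begin{lema}\label{trunc}
Let $T<\infty$ and let $h_0$ be admissible. There are $c,\alpha_0,\delta>0$ such that, if $-\alpha_0\le\alpha<\alpha'\le\alpha_0$ and $T'=T(\alpha'h_0)\wedge(T+\delta)$, then
$$
u^{\alpha h_0}\le\omega(c(\alpha'-\alpha))\quad\text{for }t<T',\qquad
T(\alpha h_0)\ge T'+c(\alpha'-\alpha).
$$
\end{lema}

\begin{proof}
Take $M$ such that $|Z|\le M$ and $v^{\alpha h_0}+M\ge r_0+1$ for $|\alpha|\le1$ and $t\le T+1$. Take $\delta\le1$ so small that $h_0$ vanishes after $t_0=T-\delta$. For small $\eta>0$ and $|t-T|\le\delta$, set
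$$
\Phi(t,r)=\omega\Big(F(r+M)+\eta\big(2-\tfrac{t-t_0}{2\delta}\big)\Big)-M.
$$
Then $0\le r-\Phi\le2\eta f(r+M)$ and
$$
\Phi_t=\frac{\eta}{2\delta}f(\Phi+M),\qquad \Phi_r=\frac{f(\Phi+M)}{f(r+M)},\qquad \Phi_{rr}\le0,
$$
where the last inequality holds because $f'$ is nondecreasing. In this proof $v=v^{\alpha'h_0}$ and $\Phi=\Phi(t,v)$. Let $\bar v=\Phi+K\eta$ with $K=2f(M+1)$.

Where $\Phi+Z\ge r_0$, the concavity of $\log f$ and $Z\le M$ give $\Phi_rf(v+Z)\ge f(\Phi+Z)$. Elsewhere $v$ is bounded, so $v-\Phi$ and $\Phi_r-1$ are $O(\eta)$, and the same inequality holds up to an error $C\eta$. By \eqref{logc}, $f(\bar v+Z)\le f(\Phi+Z)+C\eta f(\Phi+M)$. Therefore
$$
\cP\bar v-af(\bar v+Z)\ge\eta f(\Phi+M)\Big(\frac1{2\delta}-C\Big),
$$
with $C$ independent of $\delta$. We fix $\delta$ so that $\bar v$ is a supersolution.

Where $v\le1$, and in particular on $\partial D$, we have $\bar v\ge v\ge v^{\alpha h_0}$. For small $\alpha_0$ the solutions are uniformly bounded up to time $t_0$, and $\{v(t_0)\ge1\}$ lies in a fixed compact subset of $D$. The difference $v-v^{\alpha h_0}$ solves a linear equation with bounded potential and source $(\alpha'-\alpha)h_0/a$. So at time $t_0$ it is at least $c(\alpha'-\alpha)$ on that compact set. Taking $\eta$ to be a small multiple of $\alpha'-\alpha$, we get $\bar v\ge v^{\alpha h_0}$ at $t_0$, and hence on $[t_0,T')$. Thus $u^{\alpha h_0}\le\omega(\eta)+K\eta$, and \eqref{logc} gives the first claim.

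Once the force has ended, any of these solutions satisfies $\cP v\le Cf(v+M)$. By comparison with the ODE, for small $\theta$,
\begin{equation}\label{ode}
\text{if $v(t)+M\le\omega(\theta)$, the solution exists up to time $t+c\theta$.}
\end{equation}
Letting $t\uparrow T'$ gives the second claim.
\end{proof}

The randomness enters the rest of the paper only through the next lemma.

\begin{lema}\label{regular}
Almost surely, for all $h_0,k\in\cH$ with $h_0$ admissible, there are $\ell\in\R$ and $C_1>0$ such that
\begin{align}
T(\alpha h_0)&\ge T-C_1\alpha&&\text{for small }\alpha>0,\label{R1}\\
T\big(\beta(k-\ell h_0)-C_1\beta^2h_0\big)&>T&&\text{for small }\beta\ne0.\label{R2}
\end{align}
Moreover, the law of $T$ has a density.
\end{lema}

\begin{proof}
Fix $h_0,k\in\cH$ with $h_0\ge0$, $h_0\ne0$, and let $t_0$ be the last time in the support of $h_0$. Fix also a Borel null set $\mathcal N_0\subset\R$. For a given realization, put
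$$
\sT(\alpha,\beta)=T(\alpha h_0+\beta k),\qquad \sA(t,\beta)=\sup\{\alpha:\sT(\alpha,\beta)>t\}.
$$
The set $\{\sT>t\}$ is open and convex. So $\sA(t,\cdot)$ is concave, and it is finite near any point where it is finite. Let $\mathcal N$ be the Borel set of $(t,\beta)$ at which $\sA$ is finite and
$$
\liminf_{\xi\to0}\xi^{-2}\big(\sA(t,\beta+\xi)+\sA(t,\beta-\xi)-2\sA(t,\beta)\big)=-\infty.
$$
Concave functions are twice differentiable almost everywhere. By Fubini's theorem, $\mathcal N^\beta=\{t:(t,\beta)\in\mathcal N\}$ is null for almost every $\beta$.

Call $(\alpha,\beta)$ \emph{bad} if $t_0<\sT(\alpha,\beta)<\infty$ and either $\sT(\cdot,\beta)$ has no finite derivative at $\alpha$, or $\sT(\alpha,\beta)\in\mathcal N^\beta\cup\mathcal N_0$. A fixed force $h$ can be absorbed in $Z$, by adding to $Z$ the solution of $\cP I=h/a$ with zero data. So Lemma \ref{trunc} applies at each point where $t_0<\sT<\infty$, and there
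\begin{equation}\label{strict}
\sT(\alpha-\xi,\beta)\ge\sT(\alpha,\beta)+c\,\xi\qquad\text{for small }\xi>0.
\end{equation}
On the interval of such $\alpha$, the monotone function $\sT(\cdot,\beta)$ thus has a finite nonzero derivative almost everywhere. Preimages of null sets under such a function are null. Hence the bad points form a null subset of the plane.

By Fubini's theorem, there is a deterministic $(\alpha,\beta)$ that is a.s.\ not bad. Being bad is a fixed measurable property of the translated function $\sT(\alpha+\cdot,\beta+\cdot)$. By the Cameron--Martin theorem, the law of this function is equivalent to that of $\sT$. Thus $(0,0)$ is a.s.\ not bad.

This gives \eqref{R1}. It also gives $T\notin\mathcal N_0$ a.s., since some $h_0\in\cH$ is admissible. By \eqref{strict}, $\sA(T,0)=0$. Let $-\ell$ be a supergradient of $\sA(T,\cdot)$ at $0$. Since $(T,0)\notin\mathcal N$,
$$
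\sA(T,\beta)\ge-\sA(T,-\beta)-C\beta^2\ge-\ell\beta-C\beta^2
$$
for small $\beta$. This is \eqref{R2} for any $C_1>C$.
\end{proof}

From now on we fix a realization as in Lemma \ref{regular} and an admissible $h_0\in\cH$, and we write $U=U_{h_0}$. For a small constant $c_1$, \eqref{R1} gives $T(2c_1\tau h_0)>t$. Lemma \ref{trunc} then yields, for small $\tau$ and $\alpha>0$,
\begin{equation}\label{typeI}
u(t)\le u^{c_1\tau h_0}(t)\le\omega(c\tau),\qquad u^{-\alpha h_0}(t)\le\omega(c\alpha).
\end{equation}
On the other hand, \eqref{ode} and \eqref{logc} give $\max u(t)\ge\omega(C\tau)$. This establishes our first result.

\begin{teo}\label{teo.rate}
Assume {\rm(H0)}. In Problems {\rm(A)} and {\rm(B)}, for every $\s>0$ and every initial datum, $T$ is a.s.\ finite and has a density. Almost surely there are $c,C>0$ such that, for $t$ close to $T$,
$$
c\,(T-t)\le F\big(\|u(\cdot,t)\|_\infty\big)\le C\,(T-t).
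$$
\end{teo}

\section{The blow-up set}\label{set}

A point $x\in\overline D$ is a \emph{blow-up point} if $u$ is unbounded in every neighborhood of $(x,T)$. By compactness there is at least one. In this section we assume (H1).

For $t'<t$ close to $T$, define
$$
\Pi_{t,t'}\varphi=\frac{\cG(t,t')[\varphi\,U(t')]}{U(t)}.
$$
These operators are given by probability kernels, and $\Pi_{t,t''}=\Pi_{t,t'}\Pi_{t',t''}$. The next lemma says that a perturbation made shortly before $T$ stays where it was made.

\begin{lema}\label{local}
There is $\mu>0$ such that $\|\Pi_{t,t'}\varphi-\varphi\|_\infty\le C_\varphi(T-t')^\mu$ for every Lipschitz function $\varphi$ and all $t'<t<T$ close to $T$.
\end{lema}

\begin{proof}
Let $\nu=1/(\gamma-1)<1$. By (H1), $\log\omega(\tau)\le C\tau^{-\nu}$. The same bound holds for $\log f(\omega(\tau))$, because $\tau f(\omega(\tau))\le2\omega(\tau/2)$. By \eqref{typeI}, $-C\le V\le Cf'(\omega(c\tau))$. Since $\frac{d}{d\tau}\log f(\omega(\tau))=-f'(\omega(\tau))$, we get
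$$
\int_0^t\sup_DV_+\le C\tau^{-\nu}.
$$
Hence the kernel of $\cG(t,t')$ is at most $e^{C\tau^{-\nu}}G$, and $U(t)\le e^{C\tau^{-\nu}}$. Also $U\ge c\,d_D$ near $T$, by Hopf's lemma and $V\ge-C$.

Take $\mu=(1-\nu)/4$ and $\tau'=T-t'$, and suppose first that $\tau\ge\tau'/2$. By \eqref{green}, the mass that $\Pi_{t,t'}(x,\cdot)$ gives to $\{|y-x|>\tau'^{\mu}\}$ is at most
$$
C\tau'^{-\mu}\exp\big(C\tau'^{-\nu}-c\,\tau'^{\,2\mu-1}\big)\le C\tau'^{\mu},
$$
since $1-2\mu>\nu$. This proves the estimate in that case. In general, split $[t',t]$ at the times $T-2^{-j}\tau'$. The operators are contractions of $L^\infty$, so the errors add up to at most $C_\varphi\sum_j(2^{-j}\tau')^\mu$.
\end{proof}

Suppose that $x_+\ne x_-$ are blow-up points, and take a Lipschitz $\varphi$ with $\varphi(x_\pm)=\pm1$. Choose $t_1$ such that $\|\Pi_{t,t_1}\varphi-\varphi\|_\infty\le1/8$ for $t_1<t<T$, and fix $t_2\in(t_1,T)$. By \eqref{dense}, \eqref{green} and $U\ge c\,d_D$, there is $k\in\cH$, supported before $t_1$, such that
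$$
\big|\cG(t,t_1)[U_k(t_1)-\varphi U(t_1)]\big|\le U(t)/8
$$
at $t=t_2$. By comparison this holds for all later $t$. Thus $|U_k/U-\varphi|\le1/4$ after $t_2$, and $\pm U_k\ge U/2$ near $(x_\pm,T)$.

Let $h=\beta(k-\ell h_0)-C_1\beta^2h_0$ be as in \eqref{R2}, so that $u^h$ is bounded up to time $T$. If $\ell\le0$, take $\beta>0$ small. Then $U_h\ge0$ near $(x_+,T)$. If $\ell>0$, take $\beta<0$ small. Then $U_h\ge0$ near $(x_-,T)$. In either case \eqref{convex} gives $u\le u^h$ near a blow-up point, which is impossible. We have obtained the following.

\begin{teo}\label{teo.point}
Assume {\rm(H0)} and {\rm(H1)}. In Problems {\rm(A)} and {\rm(B)}, for every $\s>0$ and every initial datum, there is almost surely exactly one blow-up point.
\end{teo}

\begin{rem}\label{sharp}
Let $D=(0,1)$ and $f(r)=r(\log r)^\gamma$ for large $r$, with $1<\gamma\le2$. Then the blow-up set a.s.\ contains an interval, as it does without noise \cite{L}. Indeed, Theorem \ref{teo.rate} gives $\max v\ge e^{c/\tau}$ and $f(u)\le C\tau^{-m}(1+v_+)$ with $m=\gamma/(\gamma-1)$. Heat kernel smoothing over a time $\tau^m$ gives
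$$
\max v(t+\tau^m)\le C+C\tau^{-m}\int_0^1v_+(t)\,d_D\,dx,
$$
so the integral is at least $e^{c/\tau}$. Divide $D$ into $n$ equal intervals. Along some sequence of times $t\to T$, one of them, $I$, carries a fraction $1/n$ of the integral. The Dirichlet heat kernel at time $\tau/2$ is at least $c\,d_D(x)d_D(y)e^{-C|x-y|^2/\tau}$ \cite{Zh}. If $n$ is large, it follows that $v(x,T-\tau/2)\to\infty$ along this sequence for all $x\in I$.
\end{rem}

\section{Self-similar behavior}\label{similar}

From here on we assume (H2), and $X$ denotes the blow-up point. Multiplying $a$, $f$ and the forces by constants, we may suppose that $a(X,T)=1$. Functions on the torus are regarded as periodic functions on $\R^d$. Set
$$
y=\frac{x-X}{\sqrt\tau},\qquad s=-\log\tau,\qquad \omega=\omega(\tau),\qquad
\lambda=\tau f(\omega),\qquad Q=\tau f'(\omega).
$$
Then $1\le Q\to q$, $\omega_s=\lambda$, $f(\omega)_s=Qf(\omega)$ and $\lambda_s=(Q-1)\lambda$. So $\lambda$ is nondecreasing in $s$ and $\lambda/\omega\to q-1$. Moreover, locally uniformly in $\kappa>0$,
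\begin{equation}\label{scaling}
\frac{f(\omega(\kappa\tau))}{f(\omega)}\to\kappa^{-q},\qquad
\frac{\omega(\kappa\tau)-\omega}{\lambda}\to\Gamma(\kappa):=\int_\kappa^1\xi^{-q}\,d\xi.
\end{equation}
We write
$$
u=\omega+\lambda(g+z),\qquad g=\frac{v+Z(X,T)-\omega}{\lambda},\qquad z=\frac{Z-Z(X,T)}{\lambda}.
$$
For some $\ve_0\in(0,1/2)$ we have $|z|+|a-1|\le C(|x-X|^2+\tau)^{\ve_0}$. Hence, as $(x,t)\to(X,T)$, $g\to\Gamma(\kappa)$ is equivalent to $F(u)/\tau\to\kappa$.

Let $N_s(r)=f(\omega+\lambda r)/f(\omega)$, so that $N_s(0)=1$ and $N_s'(0)=Q$. Let
$$
N(r)=(1+(q-1)r)_+^{q/(q-1)}\quad\text{if }q>1,\qquad N(r)=e^r\quad\text{if }q=1.
$$
At $r=\Gamma(\kappa)$ the functions $N,N',N''$ equal $\kappa^{-q}$, $q/\kappa$, $q\kappa^{q-2}$. By \eqref{scaling} and (H2), $N_s\to N$ in $C^2$ on compact subsets of $\{N>0\}$. The values $0$, $g$ and $g+z$ lie in the interval $I_s=\{r:-C\le\omega+\lambda r\le\omega(c\tau)\}$, which is bounded above uniformly in $s$. By convexity, $N_s-N$ and $N_s'-N'$ tend to zero uniformly on $I_s$.

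With $L=\Delta-\frac y2\cdot\nabla$ and $\tilde U=U/f(\omega)$, the equations become
\begin{align}
g_s&=Lg+e^{-s/2}b\cdot\nabla g+aN_s(g+z)-1-(Q-1)g,\label{eqg}\\
\tilde U_s&=L\tilde U+e^{-s/2}b\cdot\nabla\tilde U+\big(aN_s'(g+z)-Q\big)\tilde U.\label{eqU}
\end{align}
For small $\tau'\ge\tau$, \eqref{typeI} and the monotonicity of $\lambda$ give $f(u(T-\tau'))\le C\lambda(\tau)/\tau'$. By Duhamel's formula and \eqref{green},
$$
|\nabla_xv(t)|\le C+C\lambda\int_\tau^\infty\frac{d\tau'}{\tau'\sqrt{\tau'-\tau}}\le\frac{C\lambda}{\sqrt\tau}.
$$
Also \eqref{convex} gives $u-u^{-\alpha h_0}\le\alpha U\le u^{\alpha h_0}-u$. We take $\alpha$ proportional to $\tau$ and use \eqref{typeI}. Altogether, for each fixed $\kappa>0$,
\begin{equation}\label{bounds}
g\le C,\qquad|\nabla g|\le C,\qquad \frac c\kappa\big(g+z-\Gamma(\kappa)-o(1)\big)\le\tilde U\le C(1+|g|).
\end{equation}

Let $\rho=(4\pi)^{-d/2}e^{-|y|^2/4}$ and $\la\phi\ra=\int\phi\rho$. Let $\|\cdot\|_r$ be the norm of $L^r(\rho)$, and $\|\cdot\|=\|\cdot\|_2$. The operator $L$ has eigenvalues $-j/2$, $j\ge0$, with Hermite polynomials as eigenfunctions. We denote the spectral projections by $\pi_j$. Gross's inequality \cite{G} reads $\operatorname{Ent}(\phi^2)\le4\|\nabla\phi\|^2$. Together with the entropy inequality $\la8p\phi^2\ra\le\operatorname{Ent}(\phi^2)+\|\phi\|^2\log\la e^{8p}\ra$, it gives, for any bounded function $p$,
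\begin{equation}\label{LS}
\la\phi\,(L\phi+p\phi)\ra\le-\tfrac12\|\nabla\phi\|^2+C\la|p|\ra\|\phi\|^2,
\end{equation}
where $C$ depends only on $\sup|p|$.

We need a version of the nondegeneracy theorem of Giga and Kohn \cite{GK89}.

\begin{lema}\label{epsreg}
There are $K,c>0$ such that the following holds for all small $\tau_1$ and all $x_0\in\overline D$. If $u(x,T-\tau_1)\le\omega(K\tau_1)$ for $|x-x_0|\le K\sqrt{\tau_1}$, then $u(x,t)\le\omega(c\tau_1)$ for $|x-x_0|\le\sqrt{\tau_1}$ and $\tau\le\tau_1$.
\end{lema}

\begin{proof}
Take $M$ as in Lemma \ref{trunc} and $\mu\ge\sup_{[r_0,\infty)}f'F$. Then $\mu\ge1$ and $F^{-\mu}$ is convex. Therefore $w=\max\{F(v+M)^{-\mu},F(M)^{-\mu}+1\}$, extended by the constant outside $D$, satisfies $\cP w\le Cw^{1+1/\mu}$ weakly in $\R^d$. Center the variable $y$ at any point $x$ with $|x-x_0|\le\sqrt{\tau_1}$. The function $\Theta=\tau^\mu w$ is bounded by \eqref{typeI}, and
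$$
\Theta_s\le L\Theta+e^{-s/2}b\cdot\nabla\Theta-\mu\Theta+C\Theta^{1+1/\mu}.
$$
By \eqref{LS},
$$
\tfrac{d}{ds}\|\Theta\|\le\big(-\mu+Ce^{-s}+C\|\Theta\|^{1/\mu}\big)\|\Theta\|.
$$
If $K$ is large and $\tau_1$ is small, $\|\Theta\|$ is small at $s_1=-\log\tau_1$. It then decays exponentially. So the last two terms in the parenthesis are integrable, and $\|\Theta(s)\|\le Ce^{-\mu(s-s_1)}$. The local maximum estimate for subsolutions gives the same bound for $\Theta(0,s)$. That is, $w(x,t)\le C\tau_1^{-\mu}$.
\end{proof}

Next, the bounds on $\tilde U$ exclude nonconstant self-similar solutions and blow-up at the boundary. The instability argument is analogous to the one for self-shrinkers in \cite{CM}.

\begin{lema}\label{conv}
The point $X$ lies in $D$, and $g(\cdot,s)\to0$ locally uniformly as $s\to\infty$.
\end{lema}

\begin{proof}
Lemma \ref{epsreg} gives $\max_{|y|\le K}g\ge\Gamma(K)-o(1)$. So $|g|+\tilde U\le C(1+|y|)$, by \eqref{bounds}. On the boundary of the rescaled domain, $g\to-1/(q-1)$. If $q=1$ this limit is $-\infty$, and then $X\notin\partial D$.

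Let $\Sigma=\R^d$ if $X\in D$, and let $\Sigma$ be the tangent half-space otherwise. By parabolic estimates, any sequence of time translates of $(g,\tilde U)$ going to infinity has a subsequence that converges locally uniformly in $\Sigma\times\R$. The limit solves
\begin{equation}\label{limit}
\bar g_s=L\bar g+N(\bar g)-1-(q-1)\bar g,\qquad \bar U_s=L\bar U+(N'(\bar g)-q)\bar U.
\end{equation}
It inherits the bounds above and those in \eqref{bounds}, without the terms $z$ and $o(1)$. The function $1+(q-1)\bar g$ is nonnegative and vanishes on $\partial\Sigma$. By the strong maximum principle it is positive in $\Sigma$. Limits of time translates of $(\bar g,\bar U)$ have the same properties.

Suppose first that $\bar g$ does not depend on $s$. Since $(1+(q-1)r)N'(r)=qN(r)$, the function $\varphi=N(\bar g)$ satisfies
$$
L\varphi+(N'(\bar g)-q)\varphi=N''(\bar g)|\nabla\bar g|^2.
$$
Therefore
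\begin{equation}\label{pair}
\frac d{ds}\int_\Sigma\bar U\varphi\rho=\int_\Sigma\bar UN''(\bar g)|\nabla\bar g|^2\rho.
\end{equation}
To justify this on a half-space, cut off at distance $\ve$ from the boundary. With $p=q/(q-1)$, we have $\varphi=O(\ve^p)$ and $\nabla\varphi=O(\ve^{p-1})$ there, so the error is $O(\ve^{p-1})$.

The integral on the left of \eqref{pair} is bounded in $s$. By \eqref{bounds}, $\bar U$ is bounded below by a positive function of $y$ alone. Hence $\nabla\bar g=0$. This is impossible on a half-space. On $\R^d$, the only constant solution with $N(\bar g)>0$ is zero.

In general we use the energy of \cite{GK85},
$$
\mathcal E(s)=\int_\Sigma\Big(\tfrac12|\nabla\bar g|^2+\bar g+\tfrac{q-1}2\bar g^2-\int_0^{\bar g}N\Big)\rho.
$$
It is bounded, and $\mathcal E'=-\int_\Sigma\bar g_s^2\rho$. So the limits of translates of $\bar g$ as $s\to\pm\infty$ are stationary. By the first case, $\Sigma=\R^d$ and these limits vanish. Then $\mathcal E(\pm\infty)=0$, so $\bar g$ itself is stationary, and $\bar g=0$.
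\end{proof}

Let $\chi(x)\in[0,1]$ be a smooth cutoff, equal to $1$ near $X$ and supported in a small ball in $D$. From now on $g$ stands for $\chi g$, extended by zero to $\R^d$. It is still bounded above and uniformly Lipschitz. The derivatives of $\chi$ are supported in $\{|y|\ge ce^{s/2}\}$, so \eqref{eqg} becomes
\begin{equation}\label{eqg2}
g_s=Lg+g+R_s(g)+E,\qquad |E|\le Ce^{-\ve_0s}(1+|y|)^2.
\end{equation}
Here $R_s(r)=N_s(r)-1-Qr$. It satisfies $0\le R_s(r)\le C\min(|r|,r^2)$ on $I_s$, and $R_s(r)/r^2\to q/2$ as $(s,r)\to(\infty,0)$.

We will use the following linear fact twice. Let $\cV(y,s)$ be bounded and tend to zero locally uniformly as $s\to\infty$, and let $|\tilde b|\le Ce^{-s/2}$. Then the propagator $S$ of $\phi_s=L\phi+\cV\phi+\tilde b\cdot\nabla\phi$ satisfies
\begin{equation}\label{prop}
\sup_{0\le r\le1}\|S(s+r,s)-e^{rL}\|_{L^2(\rho)\to L^2(\rho)}\to0.
\end{equation}
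Indeed, $|\cV|\le o(1)(1+|y|)$ and $\|\,|y|\phi\|\le C\|\phi\|_{H^1(\rho)}$. So $\cV+\tilde b\cdot\nabla$ tends to zero as an operator from $H^1(\rho)$ to $L^2(\rho)$. Since $\|e^{rL}\|_{L^2\to H^1}\le Cr^{-1/2}$ for $r\le1$, Duhamel's formula gives the same smoothing bound for $S$, and then \eqref{prop}.

For a symmetric matrix $A$, put $H_A=Ay\cdot y-2\operatorname{tr}A$. Diagonalizing $A$, one checks that
\begin{equation}\label{hermite}
\pi_2(H_A^2)=8H_{A^2},\qquad \pi_1\big(H_A\,(m\cdot y)\big)=4Am\cdot y\quad(m\in\R^d).
\end{equation}
The next lemma carries the classification of \cite{FK,V} over to \eqref{eqg2}. Its first step is a discrete form of a lemma of Merle and Zaag \cite{MZ98}.

\begin{lema}\label{expansion}
There is a bounded symmetric matrix function $B(s)$ such that, for every $r<\infty$,
$$
\Big\|g(s)+\frac{H_{B(s)}}{4qs}\Big\|_r=o(1/s).
$$
Each ordered eigenvalue of $B(s)$ tends to $0$ or to $1$, and $B'(s)=o(1/s)$.
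\end{lema}

\begin{proof}
Since $|g|_s\le L|g|+C|g|+|E|$, the hypercontractivity of $e^{sL}$ \cite{G} gives, for some $l=l(r)$,
\begin{equation}\label{hyper}
\|g(s)\|_r\le C_r\big(\|g(s-l)\|+e^{-\ve_0s}\big).
\end{equation}
At integer times $s=n$, let
$$
\xi_n^+=\|\pi_{\le1}g\|,\qquad \xi_n^0=\|\pi_2g\|,\qquad \xi_n^-=\|\pi_{\ge3}g\|+e^{-\ve_0n/2},
$$
and let $\xi_n$ be their sum. By \eqref{prop} with $\cV=R_s(g)/g$,
$$
\xi^+_{n+1}\ge e^{1/2}\xi^+_n-o(\xi_n),\qquad
\xi^0_{n+1}=\xi^0_n+o(\xi_n),\qquad
\xi^-_{n+1}\le e^{-\ve_0/2}\xi^-_n+o(\xi_n).
$$
Given $\delta>0$, if $\xi_n^+\ge\delta(\xi_n^0+\xi_n^-)$ for one large $n$, this inequality persists and $\xi_n^+$ grows exponentially. Since $\xi_n\to0$, we conclude that $\xi_n^+=o(\xi_n^0+\xi_n^-)$.

If $\xi_n^0=o(\xi_n^-)$, then $\xi_n$ decays exponentially, and by \eqref{hyper} we may take $B=0$. Otherwise $\theta_n=\xi_n^-/\xi_n^0$ is bounded along a subsequence. As long as it is bounded, $\theta_{n+1}\le e^{-\ve_0/2}\theta_n+o(1)$. Hence $\theta_n\to0$ and $\xi^0_{n+1}/\xi^0_n\to1$.

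In this second case write $\pi_2g=H_{A(s)}$, and let $|A|$ be the operator norm. By \eqref{prop}, $\|g-H_A\|=o(|A|)$ and $e^{-\ve_0s}=o(|A|^2)$ for real $s\to\infty$. By \eqref{hyper} and interpolation, $\|g-H_A\|_r=o(|A|)$ for every $r<\infty$. It follows that $\|R_s(g)-\frac q2H_A^2\|=o(|A|^2)$. Projecting \eqref{eqg2} and using \eqref{hermite}, we get
$$
A'=4qA^2+o(|A|^2).
$$
The ordered eigenvalues $\mu_1\le\dots\le\mu_d$ of $A$ therefore satisfy $\mu_i'=4q\mu_i^2+o(|A|^2)$ almost everywhere. If $\mu_d\ge-\mu_1$ at a late time, this persists and $\mu_d$ increases, which contradicts $A\to0$. So $|A|=-\mu_1$ for large $s$, and integration gives $|A|\sim1/(4qs)$.

Put $B=-4qsA$. It is bounded and $sB'=B-B^2+o(1)$. Its ordered eigenvalues satisfy the same scalar equation. At late times they can cross a level other than $0$ and $1$ in only one direction, so they converge. The limits must be $0$ or $1$. Hence $B-B^2\to0$ and $sB'\to0$.
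\end{proof}

\section{The blow-up profile}\label{profile}

We now use the quadratic term in \eqref{R2}. If $B$ has a degenerate direction, a perturbation that moves the singularity in that direction makes the remainder $\cR$ in \eqref{convex} too large.

\begin{lema}\label{nondeg}
$B(s)$ tends to the identity matrix.
\end{lema}

\begin{proof}
Suppose instead that the least eigenvalue of $B(s)$ tends to zero. We fix a small $\delta>0$ and then a large integer $n$. The unnumbered constants in this proof do not depend on $\delta$ or $n$.

\emph{Step 1: an invariant cone.} Let $\cU$ solve $\cP\cU=V\cU$ for $s\ge n$, with zero boundary values and $|\cU|\le e^nf(\omega)$ at $s=n$. Put $\phi=\chi\,\cU/f(\omega)$ and $[\cU]_j=\la\phi(j)\ra$. We use the bracket in the same way for other functions.

Let $\cV$ and $\tilde b$ be the potential and the drift in \eqref{eqU}, set equal to zero off the support of $\chi$. Then $\cV=\tilde q\,g+O(e^{-\ve_0s}(1+|y|)^2)$, where $\tilde q$ is bounded and tends to $q$ locally uniformly. By Lemma \ref{expansion},
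\begin{equation}\label{pot}
\Big\|\cV(s)+\frac{H_{B(s)}}{4s}\Big\|_4=o(1/s).
\end{equation}
The function $\phi$ solves $\phi_s=L\phi+\cV\phi+\tilde b\cdot\nabla\phi$ up to a cutoff error. This error is supported in $\{|y|\ge ce^{s/2}\}$. By the maximum principle and \eqref{green}, it is at most $e^{Cs}(1+(s-n)^{-1/2})$. Because of the Gaussian weight,
\begin{equation}\label{cut}
\|\phi(j+r)-S(j+r,j)\phi(j)\|\le e^{-3j}\qquad(j\ge n,\ 0\le r\le1).
\end{equation}
Say that $\cU$ is \emph{in the cone} at time $j$ if
$$
[\cU]_j>\delta\big(\|\pi_{\ge1}\phi(j)\|+e^{-j}\big).
$$
The operator $e^L$ fixes constants and contracts their orthogonal complement by $e^{-1/2}$. So by \eqref{prop} and \eqref{cut}, for $n$ large, a solution that is in the cone at some time $j\ge n$ stays in it.

By \eqref{bounds} and Lemma \ref{conv}, $\tilde U\le Ce^{s/2}$ and $c\le[U]_j\le\|\chi\tilde U(j)\|\le C$. In particular, this step applies to the linear combinations below.

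\emph{Step 2: the perturbation.} Choose a unit vector $m$ with $B(n)m\cdot m\le1/8$. Approximate $m\cdot y$ within $\delta$ in $L^2(\rho)$ by a compactly supported truncation. By \eqref{dense} there is $k\in\cH$, supported before $s=n$, such that at $s=n$
$$
\|\chi U_k/f(\omega)-m\cdot y\|\le2\delta,\qquad |U_k|\le e^{n/2}f(\omega).
$$
Let $h=\beta(k-\ell h_0)-C_1\beta^2h_0$ be as in \eqref{R2}, and put $U_*=U_k-\ell U$. The function $u^h$ is bounded up to time $T$, while $u$ is bounded below and tends to infinity on $\{|y|\le1\}$. So $[u^h-u]_j<0$ for large $j$. By \eqref{convex},
$$
\beta[U_*]_j+[\cR]_j\le C_1\beta^2[U]_j\qquad\text{for large }j.
$$
Here $\cR\ge0$, and $\beta$ is arbitrarily small and of either sign. Hence
\begin{equation}\label{key}
[U_*]_j\to0,\qquad \limsup_{j\to\infty}\,[\cR]_j\le C_2\beta^2,
\end{equation}
with $C_2$ independent of $\beta$.

For a suitable $C$, both solutions $C\delta U\pm U_k$ are in the cone at time $n$. So $|[U_k]_j|\le C\delta[U]_j$ for all $j\ge n$, and \eqref{key} gives $|\ell|\le C\delta$. Moreover, neither $U_*$ nor $-U_*$ ever enters the cone. Otherwise $\pm U_*-\ve U$ would enter it for some $\ve>0$, and we would have $|[U_*]_j|\ge c\ve$ from then on.

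\emph{Step 3: slow decay.} Now let $\phi=\chi U_*/f(\omega)$. Write $\pi_1\phi(j)=m_j\cdot y$ and $\varrho_j=\|\pi_{\ge2}\phi(j)\|+e^{-j}$. Step 2 gives
$$
m_n=m+O(\delta),\qquad \varrho_n\le C\delta|m_n|,\qquad |\la\phi(j)\ra|\le\delta\big(\sqrt2\,|m_j|+\varrho_j\big)\quad(j\ge n).
$$
As long as $\varrho_j\le C\delta|m_j|$, \eqref{prop} and \eqref{cut} give
$$
|m_{j+1}|\ge(e^{-1/2}-o(1))|m_j|,\qquad \varrho_{j+1}\le e^{-1}\varrho_j+o(|m_j|).
$$
For $n$ large, the inequality $\varrho_j\le C\delta|m_j|$ therefore holds for all $j\ge n$, and
\begin{equation}\label{linear}
\|\phi(j+r)-e^{-r/2}m_j\cdot y\|\le C\delta|m_j|\qquad(0\le r\le1).
\end{equation}
Apply $\pi_1$ to Duhamel's formula on $[j,j+1]$. The drift and the cutoff contribute $O(e^{-j/2}|m_j|)$. The potential is handled by \eqref{pot}, \eqref{linear} and \eqref{hermite}. For $\nu_j=e^{j/2}m_j$ we obtain
$$
\nu_{j+1}=\nu_j-\frac1jB(j)\nu_j+O\Big(\frac{\delta|\nu_j|}{j}\Big).
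$$
Let $\theta_j=B(j)\nu_j\cdot\nu_j/|\nu_j|^2$. Since $B^2-B\to0$ and $B'=o(1/s)$,
$$
\theta_{j+1}=\theta_j-\frac{2\theta_j(1-\theta_j)+O(\delta)}{j},\qquad
|\nu_{j+1}|^2=\Big(1-\frac{2\theta_j+O(\delta)}{j}\Big)|\nu_j|^2.
$$
We have $\theta_n\le1/4$. The sequence $\theta_j$ moves by $O(1/j)$, and it decreases whenever it lies in $[1/5,1/4]$. So $\theta_j\le1/4$ for all $j\ge n$, and $|\nu_{j+1}|^2\ge(1-\frac3{4j})|\nu_j|^2$. Thus $|\nu_j|^2\ge cj^{-3/4}$, and
\begin{equation}\label{diverge}
\sum_{j\ge n}e^j|m_j|^2=\infty.
\end{equation}

\emph{Step 4: the remainder.} Fix $J>n$, and take $\beta>0$ small depending on $J$. The function $\cR/f(\omega)$ solves \eqref{eqU} with a nonnegative source. Recall that $u^h-u\ge U_h$ and that $N_s''\ge q/2$ near zero. So for $|y|\le1$ and $n\le s\le J+1$ the source is at least
$$
c\,\tau\,(U_h/\lambda)_+^2=c\,e^s\big(\beta\phi-C_1\beta^2\tilde U\big)_+^2.
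$$
By \eqref{linear}, its integral over $\{|y|\le1\}\times[j,j+\frac12]$ is at least $c\beta^2e^j|m_j|^2$, for $n\le j\le J$.

The coefficients of \eqref{eqU} are uniformly bounded on $\{|y|\le2\}$. The Green function of that cylinder is therefore bounded below between points of $\{|y|\le1\}$, for time lags in $[\frac12,1]$ \cite{A}. Fix a smooth $\zeta(y)\ge0$, not zero, supported in the unit ball. At $s=j+1$, the part of $\cR$ produced by the source during $[j,j+\frac12]$ is at least $c\beta^2e^j|m_j|^2f(\omega)\zeta$.

Let $\cU_j$ be the solution of the linearized equation that equals $f(\omega)\zeta$ at $s=j+1$. For small $c$ and $\delta$, $\cU_j-cU$ is in the cone at that time. So $[\cU_j]_i\ge c$ for all $i>j$. By superposition,
$$
[\cR]_i\ge c\beta^2\sum_{j=n}^Je^j|m_j|^2\qquad(i>J).
$$
By \eqref{key}, the sum is bounded independently of $J$. This contradicts \eqref{diverge}.
\end{proof}

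We now know that
\begin{equation}\label{inner}
\Big\|g(s)+\frac{|y|^2-2d}{4qs}\Big\|_4=o(1/s).
\end{equation}
It remains to carry this information beyond the parabolic scale. As in the deterministic theory \cite{HV93,V}, we do so by moving the center. Let $x\to X$, $x\ne X$, and set
$$
s_0=-2\log|x-X|,\qquad \eta=\frac1{4qs_0},\qquad \tau_*=e^{-s_*}=\eta e^{-s_0}=\frac{|x-X|^2}{8q|\log|x-X||}.
$$
We must show that $F(u(x,t))\sim\tau+\tau_*$. If $\tau\ge|x-X|^2$, or if $x=X$, this follows from Lemma \ref{conv}. So assume $s\ge s_0$.

Let $\vartheta=(x-X)/|x-X|$ and $g^x(y,s)=g(y+e^{(s-s_0)/2}\vartheta,s)$. This function solves \eqref{eqg2} with a translated error. For any fixed $l$ and $x$ close to $X$, the error is at most $\eta^2(1+|y|)^2$ on $[s_0,s_*+l]$. By \eqref{inner} and H\"older's inequality,
$$
\|g^x(s_0)\|\le C\eta,\qquad \la g^x(s_0)\ra=-\eta(1+o(1)).
$$
By \eqref{LS} and the bounds on $R_s$,
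$$
\tfrac d{ds}\|g^x\|\le\|g^x\|+C\|g^x\|^2+C\eta^2,\qquad
-C\eta^2\le\tfrac d{ds}\la g^x\ra-\la g^x\ra\le C\|g^x\|^2+C\eta^2.
$$
Since $\eta e^{s-s_0}=e^{s-s_*}$, integration gives, for $s_0\le s\le s_*-C$,
\begin{equation}\label{growth}
\|g^x(s)\|\le Ce^{s-s_*},\qquad \la g^x(s)\ra=-(1+o(1))e^{s-s_*}+O(e^{2(s-s_*)}).
\end{equation}
Passing to subsequences, there are three cases.

\emph{Case $\tau/\tau_*\to\infty$.} By \eqref{growth} and the Lipschitz bound, $g^x(0,s)\to0$. Hence $F(u)\sim\tau$.

\emph{Case $\tau/\tau_*$ bounded above and below.} The functions $g^x(\cdot,s_*+\cdot)$ are bounded above and uniformly Lipschitz in $y$. Their means are bounded below locally in time, by the differential inequality above. So they have locally uniform subsequential limits $\bar g$ on $\R^d\times\R$. Each limit solves the first equation in \eqref{limit}. As $s\to-\infty$, it satisfies $\|\bar g\|\le Ce^s$ and $\la\bar g\ra\sim-e^s$. The energy estimate then gives $\|\nabla\bar g\|\le Ce^s$ along a sequence $s\to-\infty$.

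The derivatives $\phi=\partial_i\bar g$ solve $\phi_s=L\phi+(\frac12+N'(\bar g)-q)\phi$. By \eqref{LS}, $\frac d{ds}\|\phi\|\le(\frac12+C\|\bar g\|)\|\phi\|$. Integrating from $-\infty$ along that sequence, we get $\phi=0$. So $\bar g$ solves an ODE. Writing $\bar g=\Gamma(\kappa(s))$, this ODE is $\kappa'=\kappa-1$, and the behavior at $-\infty$ gives $\kappa=1+e^s$. Consequently, for every $l$,
\begin{equation}\label{middle}
\frac{F(u(x',t))}{\tau+\tau_*}\to1\quad\text{uniformly for }|x'-x|\le l\sqrt{\tau_*},\quad l^{-1}\le\frac{\tau}{\tau_*}\le l.
\end{equation}

\emph{Case $\tau/\tau_*\to0$.} By \eqref{middle}, Lemma \ref{epsreg} applies at $x$ with $\tau_1=\tau_*/(2K)$. Consider
$$
w(\xi,t')=\frac{v(x+\sqrt{\tau_*}\,\xi,\,T+\tau_*t')+Z(X,T)-\omega(\tau_*)}{\lambda(\tau_*)},\qquad -\frac1{2K}\le t'<0.
$$
It satisfies
$$
w_{t'}-\Delta w-\sqrt{\tau_*}\,b\cdot\nabla w=\frac{af(u)}{f(\omega(\tau_*))}\ge0.
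$$
By Lemma \ref{epsreg}, both $w$ and the right side are bounded above for $|\xi|^2\le1/(2K)$. At the initial time, \eqref{middle} and the gradient bound give $w\ge-C(1+|\xi|)$. The same bound holds on the lateral boundary, where $w$ does not depend on time. Comparison with $-C(\sqrt{1+|\xi|^2}+C'(t'+1))$ bounds $w$ locally from below.

By interior estimates, the functions $w(0,\cdot)$ are then equicontinuous up to $t'=0$. By \eqref{middle}, $w(0,t')\to\Gamma(1-t')$ for each $t'<0$. Hence $w(0,t')\to\Gamma(1)=0$ when $x\to X$ and $t'\to0$ together. That is, $F(u)\sim\tau_*$.

Away from $X$ the function $v$ is locally bounded, so it extends continuously to $t=T$, and the last estimate passes to that limit. Undoing the normalization $a(X,T)=1$ gives $F(u)\sim a(X,T)(\tau+\tau_*)$. In Problem (A) we have $a=1$, and in Problem (B) we have $F(u)/a=1/\psi$. The proof of our main result is complete.

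\begin{teo}\label{teo.profile}
Assume {\rm(H0)} and {\rm(H2)}. For every $\s>0$ and every $u_0\in C_0(\overline D)$, with probability one, the solution of Problem {\rm(A)} explodes at a finite time $T$ and at exactly one point $X$. This point lies in $D$, the limit $u(x,T)$ exists for $x\ne X$, and
$$
\int_{u(x,t)}^\infty\frac{d\xi}{f(\xi)}=(1+o(1))\Big(T-t+\frac{|x-X|^2}{8q\,\big|\log|x-X|\big|}\Big)
$$
as $(x,t)\to(X,T)$ with $t\le T$. The same holds in Problem {\rm(B)}, for every continuous initial datum, with $\psi$ in place of $u$:
$$
\psi(x,t)\sim\Big(T-t+\frac{|x-X|^2}{16\,\big|\log|x-X|\big|}\Big)^{-1}.
$$
\end{teo}

\begin{rem}
The proof relies on the convex dependence of the solution on the noise. It does not cover multiplicative noise, nor reactions such as $|u|^{p-1}u$ that allow explosions of both signs.
\end{rem}

\begin{thebibliography}{99}

\bibitem{A} D.~G. Aronson. Non-negative solutions of linear parabolic equations. {\em Ann. Scuola Norm. Sup. Pisa}, 22:607--694, 1968.

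\bibitem{BCMR} H.~Brezis, T.~Cazenave, Y.~Martel and A.~Ramiandrisoa. Blow up for $u_t-\Delta u=g(u)$ revisited. {\em Adv. Differential Equations}, 1:73--90, 1996.

\bibitem{BK} J.~Bricmont and A.~Kupiainen. Universality in blow-up for nonlinear heat equations. {\em Nonlinearity}, 7:539--575, 1994.

\bibitem{C} L.~D. Chabi. Refined blow-up behavior for semilinear heat equations with arbitrarily fast growing nonlinearities. arXiv:2610.20013.

\bibitem{CS} L.~D. Chabi and Ph.~Souplet. Refined behavior and structural universality of the blow-up profile for the semilinear heat equation with non scale invariant nonlinearity. arXiv:2404.11863.

\bibitem{CCMS} O.~Chodosh, K.~Choi, C.~Mantoulidis and F.~Schulze. Mean curvature flow with generic initial data. {\em Invent. Math.}, 237:121--220, 2024.

\bibitem{CM} T.~H. Colding and W.~P. Minicozzi II. Generic mean curvature flow I; generic singularities. {\em Ann. of Math.}, 175:755--833, 2012.

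\bibitem{DKZ} R.~C. Dalang, D.~Khoshnevisan and T.~Zhang. Global solutions to stochastic reaction-diffusion equations with super-linear drift and multiplicative noise. {\em Ann. Probab.}, 47:519--559, 2019.

\bibitem{DD} G.~Da Prato and A.~Debussche. Strong solutions to the stochastic quantization equations. {\em Ann. Probab.}, 31:1900--1916, 2003.

\bibitem{DGZ} G.~K. Duong, T.~E. Ghoul and H.~Zaag. Sharp equivalent for the blowup profile to the gradient of a solution to the semilinear heat equation. arXiv:2109.03497.

\bibitem{FG} J.~Fern\'andez Bonder and P.~Groisman. Time--space white noise eliminates global solutions in reaction--diffusion equations. {\em Phys. D}, 238:209--215, 2009.

\bibitem{FRS} A.~Figalli, X.~Ros-Oton and J.~Serra. Generic regularity of free boundaries for the obstacle problem. {\em Publ. Math. IH\'ES}, 132:181--292, 2020.

\bibitem{FK} S.~Filippas and R.~V. Kohn. Refined asymptotics for the blowup of $u_t-\Delta u=u^p$. {\em Comm. Pure Appl. Math.}, 45:821--869, 1992.

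\bibitem{FKN} M.~Foondun, D.~Khoshnevisan and E.~Nualart. Instantaneous everywhere-blowup of parabolic SPDEs. {\em Probab. Theory Related Fields}, 190:601--624, 2024.

\bibitem{FN} M.~Foondun and E.~Nualart. The Osgood condition for stochastic partial differential equations. {\em Bernoulli}, 27:295--311, 2021.

\bibitem{FII} Y.~Fujishima, R.~Ichiya and N.~Ioku. Nondegeneracy and asymptotic behavior of type I blow-up for semilinear heat equations with general nonlinearities. arXiv:2610.19332.

\bibitem{GK85} Y.~Giga and R.~V. Kohn. Asymptotically self-similar blow-up of semilinear heat equations. {\em Comm. Pure Appl. Math.}, 38:297--319, 1985.

\bibitem{GK89} Y.~Giga and R.~V. Kohn. Nondegeneracy of blowup for semilinear heat equations. {\em Comm. Pure Appl. Math.}, 42:845--884, 1989.

\bibitem{GSS} P.~Groisman, S.~Saglietti and N.~Saintier. Metastability for small random perturbations of a PDE with blow-up. arXiv:1501.01724.

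\bibitem{G} L.~Gross. Logarithmic Sobolev inequalities. {\em Amer. J. Math.}, 97:1061--1083, 1975.

\bibitem{HL} M.~Hairer and C.~Labb\'e. A simple construction of the continuum parabolic Anderson model on $\R^2$. {\em Electron. Commun. Probab.}, 20, no.~43, 2015.

\bibitem{HV92} M.~A. Herrero and J.~J.~L. Vel\'azquez. Generic behaviour of one-dimensional blow up patterns. {\em Ann. Scuola Norm. Sup. Pisa}, 19:381--450, 1992.

\bibitem{HV93} M.~A. Herrero and J.~J.~L. Vel\'azquez. Blow-up behaviour of one-dimensional semilinear parabolic equations. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 10:131--189, 1993.

\bibitem{JO} M.~Joseph and S.~Ovhal. Blowup for the multiplicative stochastic heat equation with superlinear drift. arXiv:2511.23403.

\bibitem{L} A.~A. Lacey. Global blow-up of a nonlinear heat equation. {\em Proc. Roy. Soc. Edinburgh Sect. A}, 104:161--167, 1986.

\bibitem{LSU} O.~A. Lady\v{z}enskaja, V.~A. Solonnikov and N.~N. Ural'ceva. {\em Linear and quasi-linear equations of parabolic type}. Amer. Math. Soc., 1968.

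\bibitem{M} F.~Merle. Solution of a nonlinear heat equation with arbitrarily given blow-up points. {\em Comm. Pure Appl. Math.}, 45:263--300, 1992.

\bibitem{MZ97} F.~Merle and H.~Zaag. Stability of the blow-up profile for equations of the type $u_t=\Delta u+|u|^{p-1}u$. {\em Duke Math. J.}, 86:143--195, 1997.

\bibitem{MZ98} F.~Merle and H.~Zaag. Optimal estimates for blowup rate and behavior for nonlinear heat equations. {\em Comm. Pure Appl. Math.}, 51:139--196, 1998.

\bibitem{MWX} J.-C. Mourrat, H.~Weber and W.~Xu. Construction of $\Phi^4_3$ diagrams for pedestrians. In {\em From particle systems to partial differential equations}, pages 1--46. Springer, 2017.

\bibitem{QS} P.~Quittner and Ph.~Souplet. {\em Superlinear parabolic problems}. Birkh\"auser, second edition, 2019.

\bibitem{SZ} M.~Salins and Y.~Zhang. Positive probability of explosion for stochastic heat equation with superlinear accretive reaction term and polynomially growing multiplicative noise. arXiv:2605.11319.

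\bibitem{SX} A.~Sun and J.~Xue. Generic mean curvature flows with cylindrical singularities. Preprint, 2022.

\bibitem{V} J.~J.~L. Vel\'azquez. Classification of singularities for blowing up solutions in higher dimensions. {\em Trans. Amer. Math. Soc.}, 338:441--464, 1993.

\bibitem{Zh} Q.~S. Zhang. The boundary behavior of heat kernels of Dirichlet Laplacians. {\em J. Differential Equations}, 182:416--430, 2002.

\end{thebibliography}
\end{document}
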